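# Singularities of spheres in generic sub-Riemannian problem of Martinet type

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sub-Riemannian problem for a Martinet distribution with a generic smooth metric is considered. The germ of a sphere at the endpoint of an optimal singular curve is studied by singular perturbation methods, and all minimizers that end on this germ are described. As a consequence, it is proved that there are exactly two such germs up to $C^1$-diffeomorphisms, and that every small sphere contains one of each. This solves the Martinet case of a problem of Agrachev.

## Introduction

Ardentov and Sachkov [5] found the cut time on the Engel group and named spheres and their singularities as a next object of study. Nilpotent models are solved because they approximate generic structures. Near a singular minimizer, however, the sphere of a generic structure does not resemble the sphere of its model. This paper determines the generic sphere there, in the first case where the difficulty appears. The theorem of [5] is one of the inputs.

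A sub-Riemannian structure is a bracket generating distribution $\Delta$ with a scalar product. The distance $d$ from a fixed point $q_0$ is the least length of a horizontal curve, and a curve that realizes it is a *minimizer*. A horizontal curve is *singular* if its control is a critical point of the endpoint mapping $\mathrm{End}$, and *regular* otherwise. Where all minimizers are regular, $d$ has the singularities familiar from Riemannian geometry. At the endpoint of a singular minimizer it need not even be Lipschitz. The simplest distribution with singular minimizers is the Martinet distribution $\ker(dz-y^2dx)$.

Agrachev [1, Problem IV] asked for a $C^1$-classification of the germs of spheres at points of optimal singular curves for generic metrics, first for the Martinet distribution and then for the Engel distribution. Here two germs are equivalent if a germ of a $C^1$-diffeomorphism of the ambient space takes one to the other. We prove that in the Martinet case there are two normal forms:

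$$
\text{(I)}\quad z=-s_+^{5/2}\,|y|,\qquad\qquad \text{(II)}\quad z=-s_+^2\,|y|-y_+^2\,|s|,
$$

where $s_+=\max(s,0)$. A small sphere meets the singular curve through its center at two points. **For a generic metric, the germ is of type (I) at one of these points and of type (II) at the other** (Theorem 4.4 and Corollary 4.5).

Optimality of short singular arcs was proved by Montgomery [11] and by Liu and Sussmann [10]. The sphere of the flat Martinet structure was computed by Agrachev, Bonnard, Chyba and Kupka [4]. For general Martinet metrics, Bonnard and Trélat [6] described geodesics by a perturbed pendulum and studied the trace of the sphere on the Martinet surface. Trélat [14] found the contact of accessibility sets with the singular direction, and Agrachev [2] studied tangent hyperplanes to balls. The pendulum description and the tangency of the sphere to $\Delta$ come from these works. The recent regularity theorem of Rizzi and Rovelli [12] assumes an index condition that excludes the Martinet case.

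A $C^1$-classification needs more than asymptotics of the sphere. One has to know exactly which points are reached by several minimizers. The proof consists of the following steps:

1. The sphere is shown to be a graph, and the minimizers ending on it are divided into three types (Section 2).
2. The geodesics of each type are shown to form families that are mapped diffeomorphically by the exponential mapping (Section 3).
3. The curves along which two families compete are found, together with the angles between their sheets (Subsections 4.1, 4.2).
4. These data are shown to determine the germ (Subsection 4.3).

## 1. Problem statement and previously obtained results

In this section we fix coordinates and state the known results that we use.

### 1.1. Problem statement

Let $M$ be a complete three-dimensional sub-Riemannian manifold of rank two. A *Martinet point* is a point where $\Delta^2=\Delta$ and $\Delta^3=TM$. Such points form a surface transversal to $\Delta$ and foliated by singular curves. Let $\gamma\colon[0,r]\to M$ be a unit speed curve of this foliation, with $q_0=\gamma(0)$ and $q=\gamma(r)$. We assume that $\gamma$ is the only minimizer from $q_0$ to $q$. This holds for small $r$ [10, 11].

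Let $y$ be the signed distance from the Martinet surface near $\gamma$. Let $X_2$ be its horizontal gradient, and complete it to an orthonormal frame $X_1,X_2$. Choose coordinates $(x,z)$ on the surface in which $X_1=\partial_x$ and $\gamma(t)=(t,0)$, and extend them as constants along $X_2$. Then

$$
X_1=a\,\partial_x+c\,\partial_z,\qquad X_2=\partial_y,\qquad a|_{y=0}=1,\quad c=O(y^2).
$$

On $\{z=0\}$ we write

$$
a=1+\kappa(x)y+O(y^2),\qquad c=\tfrac12m(x)y^2+\tfrac13n(x)y^3+O(y^4). \tag{1.1}
$$

The Martinet condition gives $m\ne0$, and we choose the sign of $z$ so that $m>0$. The functions $m,n$ are intrinsic up to a common constant factor, except that $y\mapsto-y$ changes the signs of $\kappa$ and $n$. We make the following assumptions.

- **(H1)** $\kappa\not\equiv0$ on $[0,r]$.
- **(H2)** $m$ attains its maximum on $[0,r]$ at a single point $x_*$. If $x_*$ is interior, then $m_{xx}(x_*)<0$. If it is an endpoint, then $m_x(x_*)\ne0$.
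- **(H3)** If $x_*<r$, then $n(x_*)\ne0$.

Put $m_*=m(x_*)$, $m_1=m(r)$ and $\mu=m_*/m_1\ge1$. Near $q$ we use the coordinate $s=r-x$.

### 1.2. Equations of geodesics

For a normal geodesic of unit speed with covector $\lambda=(p_x,p_y,p_z)$, put $\langle\lambda,X_1\rangle=\cos\theta$, $p_y=\sin\theta$ and $p=-p_z$. The Hamiltonian system gives

$$
\dot x=a\cos\theta,\quad \dot y=\sin\theta,\quad \dot z=c\cos\theta,\quad
\dot\theta=pa\Big(\frac ca\Big)_y-\frac{a_y}{a}\cos\theta,\quad \dot p=O(|y|+|p|y^2). \tag{1.2}
$$

Thus (H1) says that $\gamma$ is not normal. For large $p(0)>0$ introduce

$$
\varepsilon=p(0)^{-1/2},\qquad \tau=t/\varepsilon,\qquad Y=y/\varepsilon,\qquad w=(x,\ z/\varepsilon^2,\ p-\varepsilon^{-2}).
$$

With a prime denoting $d/d\tau$, system (1.2) becomes

$$
Y'=\sin\theta,\qquad \theta'=m(x)Y+\varepsilon\Theta,\qquad w'=\varepsilon G. \tag{1.3}
$$

The functions $\Theta$ and $G$ are smooth in $(Y,\theta,w,\varepsilon)$ up to $\varepsilon=0$, and

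$$
\Theta|_{\varepsilon=0}=(n-\tfrac12m\kappa)Y^2-\kappa\cos\theta,\qquad G=\big(a\cos\theta,\ O(Y^2),\ O(Y^2+\varepsilon|Y|)\big).
$$

The energy $E=\cos\theta+\frac12m(x)Y^2$ satisfies

$$
E'=\varepsilon\,\Xi,\qquad \Xi=\tfrac12m_xY^2a\cos\theta-\Theta\sin\theta. \tag{1.4}
$$

### 1.3. The flat case

For $\varepsilon=0$, system (1.3) is a pendulum. It describes the geodesics of the flat structure $\partial_x+\frac12my^2\partial_z,\ \partial_y$ with constant $m$.

**Theorem 1.1** ([5]). *A flat geodesic with $E>-1$ and $E\ne1$ is not minimizing on any half-line.*

Indeed, the flat structure is a quotient of the Engel group, so its minimizers lift to minimizers. These geodesics lift to the classes $C_1$ and $C_2$ of [5], where the cut time is finite.

The level $E=1$ consists of the saddle $Y=0$, $\theta\equiv0 \pmod{2\pi}$ and of two homoclinic *loops*

$$
\theta=2\alpha,\quad Y=\varrho\sin\alpha,\quad \alpha'=\sqrt m\,\sin\alpha,\qquad \varrho=2/\sqrt m,\quad 0<\pm\alpha<\pi .
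$$

We call $\pm$ the *sign* of the loop. On the arc from the saddle to the point $\alpha$, direct integration gives

$$
l:=\int(1-\cos\theta)\,d\tau=\varrho(1-\cos\alpha),\qquad
\int\tfrac12mY^2\cos\theta\,d\tau=\frac m{48}F(l,Y), \tag{1.5}
$$

where $Y$ on the right is the final value and

$$
F(l,Y)=\frac{3Y^4}{l}-6\,lY^2-l^3 .
$$

We put $F(0,0)=0$ and $F(0,Y)=+\infty$ for $Y\ne0$. Over a whole loop, $l=4/\sqrt m$ and

$$
\int Y\cos\theta\,d\tau=0,\qquad \int Y^3\cos\theta\,d\tau=\mp\frac{2\pi}{m^2},\qquad \int\Xi\,d\tau=-\frac{4m_x}{3m^{3/2}}. \tag{1.6}
$$

In the last (Melnikov) integral the term $\Theta\sin\theta\,d\tau=\Theta\,dY$ contributes nothing, since $\Theta$ is a function of $Y$ on the loop.

### 1.4. The slow manifold

We call a quantity *negligible* if it and its first derivatives in all parameters, including $\varepsilon$, are $O(e^{-c_0/\varepsilon})$ for some $c_0>0$.

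**Theorem 1.2** (Fenichel [8], see [9]; Deng [7], see [13]). *Let $w$ range over a compact set. On a fixed neighborhood $\mathcal U$ of the saddles there are coordinates $(u,v,W)$, of class $C^5$ jointly with small $\varepsilon\ge0$, in which (1.3) reads*

$$
u'=\Lambda^+u,\qquad v'=-\Lambda^-v,\qquad W'=\varepsilon\big(g(W,\varepsilon)+uv\,h\big),\qquad \Lambda^\pm\ge c_0>0 .
$$

*Here $W=w$ for $\varepsilon=0$ and on the slow manifold $\{u=v=0\}$. Let $\Phi^t$ be the flow of $g$. Given $T\asymp1/\varepsilon$, $W(0)$ and small $v(0),u(T)$, exactly one solution stays in $\mathcal U$ on $[0,T]$. For this solution $u(0)$, $v(T)$ and $W(T)-\Phi^{\varepsilon T}W(0)$ are negligible.*

We record three consequences. First, (1.3) shows that on the slow manifold

$$
Y=\varepsilon\kappa/m+O(\varepsilon^2),\qquad \theta=O(\varepsilon^2),\qquad \dot x=1+\varepsilon^2\kappa^2/m+O(\varepsilon^3). \tag{1.7}
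$$

Second, let an orbit stay in $\mathcal U$ on $[\tau_1,\tau_2]$. Its distance $D$ from the saddle in the plane $(Y,\theta)$ satisfies

$$
D(\tau)\le C\big(D(\tau_1)e^{-c_0(\tau-\tau_1)}+D(\tau_2)e^{-c_0(\tau_2-\tau)}+\varepsilon\big). \tag{1.8}
$$

Third, the *unstable fiber* of a point $\bar W=(\bar x,\dots)$ of the slow manifold consists of the points whose past orbit is asymptotic to that of $\bar W$. For $\varepsilon=0$ it is the union of the saddle and the two loops. So its part $|\alpha|\le\pi-\delta$, where $\alpha=\theta/2$, is given by

$$
Y=\varrho\sin\alpha+O(\varepsilon),\qquad x=\bar x-\varepsilon\varrho(1-\cos\alpha)+O(\varepsilon^2),\qquad \varrho=\varrho(\bar x). \tag{1.9}
$$

The remainders are $\varepsilon$ and $\varepsilon^2$ times $C^2$ functions of $(\bar W,\alpha,\varepsilon)$. Stable fibers are described in the same way, with time reversed.

## 2. Decomposition of the set of minimizers

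In this section we describe the limit shapes of minimizers whose endpoints tend to $q$.

### 2.1. The sphere as a graph

**Proposition 2.1.** *Near $q$ the sphere $\{d=r\}$ is the graph of a continuous function $z=\psi(s,y)$, and the closed ball is $\{z\ge\psi\}$. Minimizers to the points of this graph other than $q$ are normal. As their endpoints tend to $q$, we have $p(0)\to+\infty$, and $p(t)/p(0)\to1$ uniformly.*

*Proof.* Take minimizers that are not segments of the $x$-axis and whose endpoints tend to $q$. Since $\gamma$ is the only minimizer to $q$, their controls converge weakly in $L^2$ to that of $\gamma$. The norms converge too, so the convergence is strong. In particular $y,z\to0$ uniformly.

Singular curves near $\gamma$ lie in $\{y=0\}$, so these minimizers are regular and hence normal. Their final covectors $\lambda$ tend to infinity, since otherwise $\gamma$ would be normal. Every limit of $\lambda/|\lambda|$ annihilates $\Delta_q$, so it equals $\pm dz$.

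By the second order necessary condition, $\|\xi\|^2-\lambda D^2\mathrm{End}(\xi,\xi)\ge0$ on a subspace of codimension three. At $\gamma$, on variations of the second control, the form $dz\,D^2\mathrm{End}$ is a positive multiple of $\int m\,(\delta y)^2dt$. This excludes the limit $+dz$. So $p\to+\infty$ at the endpoint, and (1.2) gives $p(t)/p(0)\to1$.

At the endpoint of a regular minimizer, $d$ is touched from above by a smooth function with differential $\lambda$, because $\mathrm{End}$ is a submersion there (see [3]). Its $z$-derivative is $-p<0$. A vertical line contains at most one point of the axis, so the continuous function $d$ is strictly decreasing in $z$ near $q$. The statement follows. ∎

### 2.2. The limit problem

For $s>0$ put

$$
\Psi(s,y)=\min_{0\le l\le s}f(l),\qquad f(l)=-\mu l^3+F(s-l,y).
$$

This describes a curve that spends a part $l$ of its spare length $s$ on a loop at $x_*$, and the rest on a final arc.

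**Lemma 2.2.**

1. *If $\mu=1$, then $f$ is minimal only at $l=0$, and also at $l=s$ when $y=0$.*
2. *If $\mu>1$, there is $\chi>0$ with the following properties. For $|y|>\chi s$ the only minimum point is $l=0$. For $|y|<\chi s$ it is $l=k\rho$, where $k=2/\sqrt\mu$ and*
$$
(s,y)=\rho\,(1+k-\cos\alpha,\ \sin\alpha),\qquad (1+k)\cos\alpha>1. \tag{2.1}
$$
*For $|y|=\chi s$ these are the two minimum points, and the difference $f(k\rho)-f(0)$ has nonzero gradient in $(s,y)$.*

*Proof.* The case $y=0$ is immediate. Otherwise we may take $y=1$, by symmetry and homogeneity. Put $\sigma=s-l$ and $2\rho=\sigma+1/\sigma$. Then $f'(l)=3(4\rho^2-\mu l^2)$.

For $\mu=1$, the inequality $\partial_\sigma F\le-3\sigma^2$ gives $f(l)-f(0)\ge s^3-\sigma^3-l^3>0$ for $0<l<s$.

Let $\mu>1$. The function $2\rho-\sqrt\mu\,l$ is strictly convex in $l$ and positive near both ends of the interval. So $f$ has at most one interior local minimum, at the larger root. This root appears as a double root at some $s=s_0$, and it is simple for $s>s_0$. With $\sigma=\rho(1-\cos\alpha)$ and $1=\rho\sin\alpha$, the larger simple root is described by (2.1).

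Let $\mathcal D(s)=f(k\rho)-f(0)$. At $s_0$ the function $f$ is increasing, so $\mathcal D(s_0)>0$. Further,

$$
\mathcal D'(s)=3\big[(s+1/s)^2-(\sigma+1/\sigma)^2\big]
$$

has the sign of $s\sigma-1$. As $s$ grows, $\sigma$ decreases to $0$. So $s\sigma=\sigma^2+(1+\sigma^2)/\sqrt\mu$ decreases to $1/\sqrt\mu<1$. Thus $\mathcal D'$ changes sign at most once, from plus to minus, and $\mathcal D\to-\infty$. Hence $\mathcal D$ has one zero $s=1/\chi$, and this zero is simple. ∎

**Lemma 2.3.** *If $(s_\varepsilon,y_\varepsilon)\to(s,y)$ and $s>0$, then $\limsup_{\varepsilon\to0}48\,\varepsilon^{-3}\psi(\varepsilon s_\varepsilon,\varepsilon y_\varepsilon)\le m_1\Psi(s,y)$.*

*Proof.* Fix $l$ with $f(l)<\infty$. By (1.5), a loop with spare length $l$ and an arc with spare length $s-l$ and final height $y$ are obtained from the planar curves of Subsection 1.3 by scaling. Cut off their distant tails and reduce the total spare length slightly. This changes their integrals $\int y^2dx$ arbitrarily little.

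Shrink both curves by the factor $\varepsilon$. Insert the loop into the $x$-axis at a point that tends to $x_*$, and attach the arc at the end. A vertical segment of length $o(\varepsilon)$ adjusts the endpoint. The horizontal lift of this planar path has length at most $r$ for small $\varepsilon$. Its final value of $48z/\varepsilon^3$ is arbitrarily close to $m_1f(l)$, and $z\ge\psi$ by Proposition 2.1. ∎

### 2.3. Types of minimizers

**Proposition 2.4.** *Every sequence of minimizers to points of the sphere that tend to $q$, but differ from $q$, has a subsequence of one of the following types. The orbit stays near the saddle except as indicated.*

- *Type $\mathcal A$. The orbit ends with an arc that tends to the arc of a loop from the saddle to a point $\alpha\in(-\pi,\pi)$. The value $\alpha=0$ means that there is no arc.*
- *Type $\mathcal B$. Here $x_*=r$. The orbit makes one complete loop, at $x\to r$, and its endpoint tends to the saddle.*
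- *Type $\mathcal C$. Here $x_*<r$. The orbit makes one complete loop, at $x\to x_*$, and ends with an arc as in type $\mathcal A$.*

*Except for type $\mathcal A$ with $\alpha=0$, the point $(s,y)/\varepsilon$ has a limit with $s>0$. The limit value of $l$, which is zero for type $\mathcal A$ and $4/\sqrt{m_*}$ otherwise, minimizes $f$ there.*

*Proof.* We first show that $E\to1$ uniformly. We have $E(0)\le1$, and $\cos\theta\to1$ in measure. So if the claim fails, then $E$ takes one of the values $1\pm\delta$ at some time, for a fixed small $\delta>0$.

Center the coordinates $x,z$ at the corresponding point, and divide $x,y,z$ by $\varepsilon,\varepsilon,\varepsilon^3$. The rescaled frames converge smoothly to a flat frame, so the rescaled distances converge locally uniformly. The geodesics converge to a flat geodesic with $E=1\pm\delta$ that is minimizing on a half-line. This contradicts Theorem 1.1.

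Therefore $Y$ and $w$ are bounded, and each excursion from the saddle is close to a loop. Only the last excursion can be incomplete. Let $N$ be the number of excursions. We have

$$
\frac s\varepsilon=\int(1-a\cos\theta)\,d\tau,\qquad \frac z{\varepsilon^3}=\int\big(\tfrac12mY^2+O(\varepsilon Y^2)\big)\cos\theta\,d\tau ,
$$

and $\int|Y|\,d\tau\le C(N+1)$ by (1.8). If $N\to\infty$, then $s\ge c_0N\varepsilon$. Hence $y=o(s)$ and $z=o(s^3)$. But Lemma 2.3 gives $z=\psi\le-c_0s^3$. So $N$ is bounded.

Pass to a subsequence with complete loops at $x\to x_i$ and a final arc $\alpha$. Put $l_i=4/\sqrt{m(x_i)}$ and $l_0=\varrho(r)(1-\cos\alpha)$. By (1.5) and (1.8),

$$
\frac s\varepsilon\to l_0+\sum l_i,\qquad \frac y\varepsilon\to\bar y=\varrho(r)\sin\alpha,\qquad
\frac{48z}{\varepsilon^3}\to m_1F(l_0,\bar y)-\sum m(x_i)\,l_i^3. \tag{2.2}
$$

If the first limit is positive, Lemma 2.3 bounds the last one by $m_1\Psi$. On the other hand, $\sum m(x_i)l_i^3\le m_*(\sum l_i)^3$. Equality holds only if there is at most one complete loop and it lies at $x_*$. So this is the case, and $l=\sum l_i$ minimizes $f$. If $x_*=r$ and there is a loop, Lemma 2.2(1) gives $l_0=0$. ∎

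## 3. Diffeomorphic properties of exponential mapping

In this section we show that a geodesic of each type is determined by the coordinates $(s,y)$ of its endpoint and by the sign of its loop. Put

$$
L=\log(1/\varepsilon),\qquad e=(1-E)/\varepsilon,\qquad \sigma=t-x .
$$

For a geodesic of length $r$, the final value of $\sigma$ is $s$.

### 3.1. Passage near the saddle

A loop crosses the boundary of the strip $|Y|\le\delta$ twice near the saddle. At each crossing, the unstable and stable manifolds of the slow manifold are graphs $e=e^u(w,\varepsilon)$ and $e=e^s(w,\varepsilon)$ of $C^3$ functions. This holds because both manifolds lie in $\{E=1\}$ for $\varepsilon=0$. If the crossing is at $\tau=0$, then (1.4) and (1.7) give

$$
e^u(w,0)=-\int_{-\infty}^0\Xi\,d\tau,\qquad e^s(w,0)=\int_0^\infty\Xi\,d\tau. \tag{3.1}
$$

**Lemma 3.1.** *Let an orbit, traced in either direction of time, enter the strip $|Y|\le\delta$ near the saddle with $e$ in a fixed compact subset of $(0,\infty)$. For small $\delta$, and then small $\varepsilon$, the following hold. Put $\vartheta=\sqrt{Y^2+\varepsilon}$.*

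1. *The orbit crosses the strip with $Y$ monotone, and $|\sin\theta|\asymp\vartheta$.*
2. *As functions of $Y$, the increments of $e$, of $(t,w)$ and of $\sigma$ are $O(\delta)$, $O(\varepsilon L)$ and $O(\varepsilon\delta^2)$ respectively. The same bounds hold for their derivatives in $\log\varepsilon$ and in the entry values of $e$ and $w$.*
3. *$\partial_Yt=O(\varepsilon/\vartheta)$ and $\partial_Y\sigma=O(\varepsilon\vartheta)$.*

*Proof.* We have $\cos\theta=1-\frac12mY^2-\varepsilon e$. So $|\sin\theta|\asymp\vartheta$ while $e$ stays in a compact subset of $(0,\infty)$, and $Y$ can be taken as the independent variable:

$$
\frac{de}{dY}=\Theta-\tfrac12m_x\,aY^2\cot\theta,\qquad
\frac{d(t,w)}{dY}=\frac{\varepsilon\,(1,G)}{\sin\theta},\qquad
\frac{d\sigma}{dY}=\frac{\varepsilon(1-a\cos\theta)}{\sin\theta}. \tag{3.2}
$$

The right-hand sides are $O(1)$, $O(\varepsilon/\vartheta)$ and $O(\varepsilon\vartheta)$. Each of the operators $\partial_e,\ \partial_w,\ \varepsilon\partial_\varepsilon$ applied to $\theta$ gives $O(\vartheta)$, so these operators preserve the three bounds. It remains to integrate over $|Y|\le\delta$ and to apply Gronwall's inequality to the variational equations. In particular, $e$ changes by $O(\delta)$ and stays away from zero. ∎

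### 3.2. The initial part of a geodesic

We call a stay in $\mathcal U$ *long* if it lasts a time $t\asymp1$. By Theorem 1.2, a long stay begins on the stable manifold and ends on the unstable one, up to negligible terms.

Below we solve the matching conditions without these terms. In each case the solution is unique, and its derivatives with respect to a mismatch are bounded by a power of $1/\varepsilon$. Restoring the negligible terms therefore gives a fixed point problem for a contraction. Existence and uniqueness persist, and the solution changes by a negligible term. We omit such terms from now on.

The last long stay of a geodesic follows an orbit $\Phi^{t-r}\bar W$ of the slow manifold. We write $\bar W=(\bar x,\bar W')$.

**Lemma 3.2.** *For a geodesic from $q_0$, the point $\bar W$ is the following function of $\varepsilon$.*

1. *If no loop precedes the last long stay, then $\bar W=\bar W_0(\varepsilon)$ is of class $C^3$ up to $\varepsilon=0$. Moreover $\bar W_0'(0)=0$ and*
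$$\bar x_0=r+\varepsilon^2\int_0^r\frac{\kappa^2}m\,dx+O(\varepsilon^3).$$
2. *If $x_*<r$ and the stay is preceded by one loop of sign $\pm$ near $x_*$, then $\bar W=\bar W_\pm(\varepsilon)$. As $\varepsilon\to0$,*
$$\bar x_\pm\to r,\qquad \partial_\varepsilon\bar x_\pm\to-4/\sqrt{m_*},\qquad |\bar W'_\pm|+|\varepsilon\,\partial_\varepsilon\bar W'_\pm|\to0.$$

*Proof.* (1) The initial line $\{Y=0,\ w=0\}$ is transversal to the stable manifold, and meets it at one point with $\theta=O(\varepsilon)$. Along the stable fiber of this point $1-a\cos\theta=O(\varepsilon^2)$. So its base point has $x=O(\varepsilon^3)$. Now use (1.7).

(2) Suppose first that $x_*>0$. The first long stay is described by (1). The state at the time $t_1$ when the loop returns to $|Y|=\delta$ is then a smooth function of $(t_1,\varepsilon)$, with $e=e^u$. Another long stay follows if and only if $e^u=e^s$. By (3.1) and (1.6),

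$$
e^u-e^s=\tfrac43\,m_x(t_1)\,m(t_1)^{-3/2}+O(\varepsilon).
$$

By (H2), this has a simple zero near $t_1=x_*$. Hence $t_1$ and $\bar W_\pm$ are $C^2$ in $\varepsilon$. Formula (1.9) and its stable analogue give $\bar x_\pm=r-4\varepsilon/\sqrt{m_*}+O(\varepsilon^2)$.

Now let $x_*=0$. Trace the orbit backwards from the long stay. It follows the stable manifold round the loop and enters the strip at a time $t_1$, with slow coordinates $w_1$ and

$$
e=e^s=-\tfrac43m_xm^{-3/2}+O(\delta)+O(\varepsilon).
$$

This is positive by (H2), so Lemma 3.1 applies. The geodesic must start at the unique zero of $Y$ in this passage.

The condition that $t=0$ and $w=0$ at this zero determines $(t_1,w_1)$, because the increments are $O(\varepsilon L)$ in $C^1$. Both $(t_1,w_1)$ and its derivative in $\log\varepsilon$ are $O(\varepsilon L)$. Both $\sigma(t_1)$ and its derivative in $\log\varepsilon$ are $O(\varepsilon\delta^2)$.

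Passing to the base point of the stable fiber adds $\varepsilon\big(4/\sqrt{m_*}+O(\delta^2)+o(1)\big)$ to $\sigma$, with the same formula for the derivative in $\log\varepsilon$. By (1.7) the slow flow changes $\sigma$ only by $\varepsilon^2$ times a smooth function. So $\partial_\varepsilon\bar x_\pm=-4/\sqrt{m_*}+O(\delta^2)+o(1)$. Since $\bar x_\pm$ does not depend on $\delta$, the claim follows. ∎

### 3.3. Families of geodesics

Put $\rho=2\varepsilon/\sqrt{m_1}$. We define families of geodesics of length $r$, for small $\varepsilon$.

- The family $\mathcal A$ ends on the unstable fiber of $\bar W_0(\varepsilon)$, at a point $\alpha$ in a compact interval of $(-\pi,\pi)$.
- For $x_*<r$, the family $\mathcal C_\pm$ ends on the unstable fiber of $\bar W_\pm(\varepsilon)$, at a point $\alpha$ in a compact interval of $\{(1+k)\cos\alpha>1\}$.
- For $x_*=r$, the family $\mathcal B_\pm$ begins as in Lemma 3.2(1), makes a loop of sign $\pm$, and ends during the next passage through $|Y|\le\delta$.

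For $\mathcal B_\pm$, the entry value is $e=e^u=e_*+O(\delta)+o(1)$, where

$$
e_*=\tfrac43\,m_x(r)\,m_1^{-3/2}>0 .
$$

So Lemma 3.1 applies. The parameters of this family are $\varepsilon$ and the final value of $Y$.

**Proposition 3.3.** *On each family, the mapping from the parameters to $(s,y)$ is a $C^1$-diffeomorphism onto its image.*

*Proof.* *Family $\mathcal A$.* By (1.9) and Lemma 3.2(1),

$$
s=\rho(1-\cos\alpha)+\rho^2S_1(\alpha,\rho),\qquad y=\rho\sin\alpha+\rho^2S_2(\alpha,\rho), \tag{3.3}
$$

where $S_1,S_2$ are $C^1$ up to $\rho=0$. For $\alpha=0$ the endpoint is $O(\varepsilon^2)$-close to the slow manifold in $(Y,\theta)$, so $x=\bar x_0+O(\varepsilon^3)$. Thus $S_1(0,0)<0$ by (H1).

For fixed $\rho$, the curve (3.3) is close to a circle with center $(\rho,0)$. In the polar coordinates $(\rho-s,\,y)=R(\cos\beta,\sin\beta)$ it has the equation $R=\rho+\rho^2S(\beta,\rho)$, where $S$ is $C^1$ and $S(0,0)>0$.

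Fix a point of such a curve and let $\rho$ increase. Then $|\beta|$ does not increase, and $R\ge c_0\rho$. Also $\partial_\rho R=\cos\beta$ and $\partial_\rho\beta=-\sin\beta/R$. Hence, for small $\rho$,

$$
\frac d{d\rho}\big(R-\rho-\rho^2S\big)=-(1-\cos\beta)-2\rho S(0,0)+O(\rho|\beta|+\rho^2)<0 .
$$

So the curves with different $\rho$ are disjoint, and the Jacobian does not vanish.

*Families $\mathcal C_\pm$.* By (1.9) and Lemma 3.2(2), the endpoint is given by (2.1), up to a term that is $o(\rho)$ together with its derivatives in $\alpha$ and $\log\rho$. For (2.1), the ratio $y/s$ depends only on $\alpha$ and has positive derivative, and $\partial\log s/\partial\log\rho=1$. Injectivity and nondegeneracy therefore persist.

*Families $\mathcal B_\pm$.* At the time $t_1$ of entry into the strip, the state is a smooth function of $(t_1,\varepsilon)$. By (1.9), $\sigma(t_1)/\varepsilon$ is smooth too, and equals $4/\sqrt{m_1}+O(\delta^2)+o(1)$.

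By Lemma 3.1, the condition that the final time is $r$ determines $t_1=r+O(\varepsilon L)$, with $\partial_\varepsilon t_1=O(L)$ and $\partial_Yt_1=O(\varepsilon/\vartheta)$. Using $\varepsilon\le\vartheta^2$, we get

$$
\partial_\varepsilon s=4/\sqrt{m_1}+O(\delta^2)+o(1),\qquad \partial_Ys=O(\varepsilon\vartheta).
$$

With $y=\varepsilon Y$ fixed, $ds/d\varepsilon=\partial_\varepsilon s-(Y/\varepsilon)\,\partial_Ys>0$ for small $\delta$. This proves the claim. ∎

The endpoints of each family thus form the graph of a $C^1$ function of $(s,y)$. We denote these functions by $\psi_{\mathcal A}$, $\psi_{\mathcal C}^\pm$ and $\psi_{\mathcal B}^\pm$. The graphs lie in the closed ball, so each function is at least $\psi$.

The length is constant on a family, so the final covector annihilates its graph (the Gauss lemma). Since $p_x=(\cos\theta+pc)/a=E+O(\varepsilon)=1+O(\varepsilon)$, each of these functions has gradient

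$$
\frac1p\,(-p_x,\ \sin\theta)=\varepsilon^2\big(1+O(\varepsilon)\big)\,\big(-1+O(\varepsilon),\ \sin\theta\big). \tag{3.4}
$$

**Corollary 3.4.** *For endpoints close enough to $q$, the following hold.*

1. *Let $x_*=r$, and let $\delta'>0$ be small. Minimizers ending in the sector $|y|\le\delta's$ belong to $\mathcal B_\pm$. Those ending outside the sector $|y|\le\delta's/2$ belong to $\mathcal A$.*
2. *Let $x_*<r$, and let $\delta'>0$ be small. Minimizers ending outside the sector $|y|\le(\chi+\delta')s$ belong to $\mathcal A$. Those ending in the sector $|y|\le(\chi-\delta')s$ belong to $\mathcal C_\pm$. The others belong to $\mathcal A$ or $\mathcal C_\pm$.*

*Proof.* Argue along sequences, using Proposition 2.4 and Lemma 2.2. For type $\mathcal B$ we have $y=o(s)$. For type $\mathcal A$ with $\alpha\ne0$ we have $|y|/s\to|\cot(\alpha/2)|$. If $x_*=r$ and this limit is at most $\delta'$, the endpoint lies in the passage through $|Y|\le\delta$, so the geodesic belongs to $\mathcal B_\pm$.

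It remains to locate type $\mathcal A$ with $\alpha\to0$. If $s>0$, then (3.3) and $S_1(0,0)<0$ give $\alpha^2\ge c_0\rho$. Hence $s/|y|=O(|\alpha|)\to0$. So these endpoints lie outside all the sectors. ∎

In particular, $\psi$ is Lipschitz with constant $O(s^2)$ near each point of these sectors.

## 4. Singularities of spheres

In this section we compare the families and prove the classification.

### 4.1. Reflection of a loop

The two signs of the loop give the same value in (2.2). They differ at the next order. Put $K=4\pi n(x_*)/(3m_*^2)$.

**Lemma 4.1.** *Consider a sequence of minimizers of type $\mathcal B$ or $\mathcal C$ with a loop of sign $\pm$. Put $\tilde y=-y$ for type $\mathcal B$ and $\tilde y=y$ for type $\mathcal C$. Then*

$$
\psi(s,\tilde y)\le\psi(s,y)\pm K\varepsilon^4+o(\varepsilon^4).
$$

*Proof.* Let $I$ be the part of $[0,r]$ within distance $C\varepsilon L$ of the top of the loop, with $C$ large. By Lemma 3.1, $I$ contains $r$ for type $\mathcal B$, and contains $0$ if $x_*=0$. By (1.8), near an end of $I$ that is interior to $[0,r]$ we have $y=O(\varepsilon^2)$ and $\dot y=O(\varepsilon)$.

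Choose a function $\eta$ equal to $-1$ on $I$ and to $1$ outside the $\varepsilon$-neighborhood of $I$, with $|\dot\eta|\le C/\varepsilon$. Keep the first control $\cos\theta(t)$, and replace $y(t)$ by $\eta(t)y(t)$. The length changes by $O(\varepsilon^3)$.

By (1.1), (1.8) and Gronwall's inequality, the final values of $x$ and $z$ change by

$$
-2\kappa(x_*)\,\varepsilon^2\!\int Y\cos\theta\,d\tau+o(\varepsilon^2)\qquad\text{and}\qquad
-\tfrac23n(x_*)\,\varepsilon^4\!\int Y^3\cos\theta\,d\tau+o(\varepsilon^4),
$$

where the integrals are taken over the limit loop. By (1.6) these changes are $o(\varepsilon^2)$ and $\pm K\varepsilon^4+o(\varepsilon^4)$.

If necessary, cut off a final piece of length $O(\varepsilon^3)$. This changes $z$ by $O(\varepsilon^5)$. The new endpoint belongs to the closed ball and lies over a point within $o(\varepsilon^2)$ of $(s,\tilde y)$. The Lipschitz constant of $\psi$ there is $O(\varepsilon^2)$, and the inequality follows. ∎

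### 4.2. Cut locus on the sphere

An *edge of order* $\nu$ is a $C^1$ arc in the plane $(s,y)$ that starts at the origin, has a tangent there, and has the following property. Near each of its points $\xi\ne0$, the function $\psi$ is the minimum of two $C^1$ functions that agree on the arc, and their gradients at $\xi$ differ by a nonzero vector of length $(j+o(1))|\xi|^\nu$ as $\xi\to0$. Here $j>0$ is a constant.

**Proposition 4.2.**

1. *If $x_*=r$, then $\psi$ has one edge. It has order $5/2$ and is tangent to the ray $y=0$, $s>0$.*
2. *If $x_*<r$, then $\psi$ has two edges. They have order $2$ and are tangent to the rays $y=\pm\chi s$, $s>0$.*

*In both cases $\psi$ is $C^1$ off the edges, and $\nabla\psi\to0$ at the origin. Apart from $q$, the points over the edges are reached by exactly two minimizers, and the other points by exactly one.*

*Proof.* The limit $\nabla\psi\to0$ follows from (3.4), since $\varepsilon\to0$.

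(2) By Lemma 4.1, a sequence of minimizers of type $\mathcal C$ and sign $\pm$ must have $\pm K\ge0$. By (H3), only the family $\mathcal C$ whose sign is that of $n(x_*)$ contains minimizers near $q$. Denote its function by $\psi_{\mathcal C}$.

By Corollary 3.4, $\psi$ equals $\psi_{\mathcal A}$ or $\psi_{\mathcal C}$ away from the two rays, and equals their minimum near the rays. Formulas (2.2) and (3.4) hold on both families. So on a compact neighborhood of a point $\xi\ne0$ of a ray,

$$
48\,t^{-3}(\psi_{\mathcal C}-\psi_{\mathcal A})(t\xi)\to m_1\big(f(k\rho)-f(0)\big)\quad\text{in }C^1\text{ as }t\to0 .
$$

The limit vanishes on the ray with nonzero gradient, by Lemma 2.2. The implicit function theorem gives the two edges, their tangents and their order.

(1) In the sector $|y|\le\delta's$ we have $\psi=\min(\psi^+,\psi^-)$, where $\psi^\pm=\psi_{\mathcal B}^\pm$. Outside a smaller sector, $\psi=\psi_{\mathcal A}$.

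After a loop of sign $\pm$ we have $\pm\sin\theta<0$. So $\partial_y(\psi^+-\psi^-)<0$ by (3.4). On any fixed ray $y=\beta s$ with $\beta\ne0$, minimizers near $q$ have the sign of $\beta$, by Proposition 2.4. Therefore $\psi^+=\psi^-$ exactly on one curve $y=y_*(s)$. This curve is $C^1$ for $s>0$, and $y_*=o(s)$.

We now find its position. By (3.1), (3.2) and (1.6), the final value of $e$ tends to $e_*$ as $\varepsilon,Y\to0$. Hence

$$
\partial_y\psi^\pm=\mp\,\varepsilon^2\sqrt{m_1Y^2+2e_*\varepsilon}\;(1+o(1)),\qquad s=\frac{4\varepsilon}{\sqrt{m_1}}\,(1+o(1)). \tag{4.1}
$$

Suppose that $y_*\le0$ along a sequence. The other case is symmetric. The points over $(s,\pm|y_*|)$ are reached by minimizers of type $\mathcal B$ and sign $\pm$. Applying Lemma 4.1 to both gives

$$
\psi^+(s,y_*)-\psi^+(s,-y_*)=K\varepsilon^4+o(\varepsilon^4).
$$

Write $|y_*|=\varepsilon^{3/2}b$ and integrate (4.1). In either case we obtain

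$$
2\int_0^{b}\sqrt{m_1t^2+2e_*}\;dt\to|K| .
$$

So $b$ has a finite limit $b_*$. By (4.1), the jump of $\partial_y\psi$ across the curve is

$$
2\varepsilon^{5/2}\sqrt{m_1b_*^2+2e_*}\;(1+o(1)),
$$

which is asymptotic to a positive multiple of $s^{5/2}$.

It remains to find the tangent. On the curve, $Y=O(\sqrt\varepsilon)$. The last right-hand side in (3.2) differs from its value on the limit loop by $O(\varepsilon^2/\vartheta+\varepsilon^2L)$. Integrating and using (1.9), we get $s=4\varepsilon_\pm/\sqrt{m_1}+O(\varepsilon^2L)$ for the two families. Hence $\varepsilon_+-\varepsilon_-=O(\varepsilon^2L)$.

By (3.4), $\partial_s(\psi^+-\psi^-)=O(\varepsilon^3L)=o(\varepsilon^{5/2})$. Thus $y_*'(s)\to0$, and the curve is an edge of order $5/2$.

The count of minimizers follows from Proposition 3.3 and Corollary 3.4. ∎

### 4.3. Normal forms

**Lemma 4.3.** *The germ of the graph of $\psi$ is $C^1$-equivalent to (I) in case (1) of Proposition 4.2, and to (II) in case (2).*

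*Proof.* We treat case (2). After a linear change, the edges are graphs $y=f_1(s)$ and $s=f_2(y)$ tangent to the positive half-axes. Extend $f_1,f_2$ by zero to negative arguments. The $C^1$-diffeomorphism $(s,y)\mapsto(s-f_2(y),\,y-f_1(s))$ takes the edges to the half-axes.

After scaling $s$ and $y$, the normal derivative of $\psi$ drops across these half-axes by $2s^2k_1(s)$ and $2y^2k_2(y)$. The functions $k_1,k_2$ are continuous and equal to $1$ at zero. Extend them by $1$ to negative arguments, and put

$$
\tilde y=y+\int_0^y\big(k_1(s+t)-k_1(t)\big)\,dt,\qquad
\tilde s=s+\int_0^s\big(k_2(y+t)-k_2(t)\big)\,dt .
$$

This is a germ of a $C^1$-diffeomorphism that fixes both axes pointwise. It has $\partial_y\tilde y=k_1(s)$ on the $s$-axis and $\partial_s\tilde s=k_2(y)$ on the $y$-axis.

So $\psi$ and $-\tilde s_+^2|\tilde y|-\tilde y_+^2|\tilde s|$ have the same jumps of gradient. Their difference $\varphi$ is $C^1$ off the origin. Since $\nabla\varphi\to0$, it is $C^1$ at the origin too. The mapping $(s,y,z)\mapsto(\tilde s,\tilde y,z-\varphi)$ takes the graph to (II).

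In case (1), straighten the single edge, write the drop as $2s^{5/2}k_1(s)$, and use the same $\tilde y$ with $\tilde s=s$. ∎

**Theorem 4.4.** *Let a singular curve $\gamma$ of Martinet points be the only minimizer from $q_0$ to $q$, and let (H1)–(H3) hold. Then the germ at $q$ of the sphere with center $q_0$ is $C^1$-equivalent to*

$$
z=-s_+^{5/2}|y|\quad\text{if }x_*=r,\qquad\qquad z=-s_+^2|y|-y_+^2|s|\quad\text{if }x_*<r .
$$

*These two germs are not equivalent. The equivalence takes the points reached by more than one minimizer to the singular points of the normal form other than the origin.*

*Proof.* Apply Propositions 2.1 and 4.2 and Lemma 4.3. The set where a surface is not a $C^1$ submanifold is preserved by $C^1$-diffeomorphisms, and so is the tangent cone of this set. The cone consists of one ray for (I) and of two rays for (II). ∎

**Corollary 4.5.** *Let $q_0$ be a Martinet point, and suppose that $\kappa(0)\,m_x(0)\,n(0)\ne0$. This holds for an open dense set of metrics. Then every sufficiently small sphere with center $q_0$ has a singularity of type (I) at the endpoint of the singular arc along which $m$ increases, and a singularity of type (II) at the endpoint of the opposite arc.*

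*Proof.* For small $r$, both arcs are unique minimizers and satisfy (H1)–(H3). On the first arc $x_*=r$, and on the second $x_*=0$.

Up to sign, the numbers $\kappa(0)$, $m_x(0)/m(0)$ and $n(0)/m(0)$ are analytic functions of a finite jet of the metric at $q_0$. None of them vanishes identically. Indeed, the coefficients in (1.1) can be chosen freely, and all germs of distributions at Martinet points are equivalent to $\ker(dz-y^2dx)$. ∎

## 5. Conclusion

The germs of generic spheres at points of optimal singular curves have been classified for the Martinet distribution. There are two classes and no moduli. The class is decided by the place where a minimizer can most profitably make a small loop. If this place is the end of the singular arc, the sphere has one edge, along which the angle between its sheets has order $5/2$. Otherwise it has two edges, and the angle has order $2$.

The Engel case of Agrachev's problem is not settled here. In that case a minimizer can have a nontrivial arc at its beginning as well as at its end. A formal computation of the analogue of the function $\Psi$ suggests that the ratio $m(0)/m(r)$ then becomes a continuous invariant of the germ. We have not proved this.
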